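\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\x}{{\bf x}}
\newcommand{\bo}{{\bf o}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Instability and symmetry breaking\\ near the Sadovskii vortex patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

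\begin{abstract}
The Sadovskii vortices of Abe, Choi, Jeong, Sim and Woo are traveling dipoles of the planar Euler equations that maximize the energy at fixed impulse and $L^p$-norm. They form an orbitally stable set in the class of odd vorticities that are nonnegative in the upper half-plane. We prove that for all large $p$ they are exponentially unstable for the linearized equations in the whole plane. The largest symmetry-breaking growth rate is asymptotic to $\sqrt p/(2\pi)$, and the unstable eigenvalues obey a Weyl law. Analogous results hold for nearly touching pairs of vortex patches and for a family of $C^\infty$ Sadovskii vortices.

The symmetry also breaks at the level of steady flows. We construct a curve of symmetric translating patch pairs whose gap closes, and show that it carries infinitely many bifurcation points. The bifurcating pairs consist of two patches with equal areas and opposite vorticities that are not mirror images of each other.
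\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Sadovskii Vortices and Their Symmetry}

Two vortices of opposite sign can travel together without changing shape. As the gap between two such uniform vortices closes, the pairs computed by Pierrehumbert \cite{Pi} approach the touching configuration of Sadovskii \cite{Sa}, whose existence was proved in \cite{CJS,HT}. Most of the theory of these dipoles assumes that the lower vortex is the mirror image of the upper one, both in the steady flow and in its perturbations. Nothing enforces this symmetry in a fluid. It is therefore natural to ask whether a dipole remains stable without it, and whether two equal and opposite vortices that translate steadily must have it. We show that near the Sadovskii patch both answers are negative.

Consider the Euler equations
\[
\partial_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad -\Delta\psi=\omega\quad\text{in }\R^2,\qquad \nabla^\perp=(\partial_2,-\partial_1).
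\]
A vorticity that is odd in $x_2$ is identified with its restriction to $\R^2_+=\{x_2>0\}$. Let $\cG$ be the inverse of the Dirichlet Laplacian there, and set
\[
E(\omega)=\frac12\int_{\R^2_+}\omega\,\cG[\omega]\dd\x,\qquad I(\omega)=\int_{\R^2_+}x_2\,\omega\dd\x .
\]
A function is \emph{Steiner symmetric} if it is even in $x_1$ and nonincreasing in $|x_1|$. By a \emph{dipole} with speed $W>0$ we mean a nonzero, bounded, compactly supported, Steiner symmetric solution of
\begin{equation}\label{eq:dipole}
\omega=f(\Psi),\qquad \Psi=\cG[\omega]-Wx_2\qquad\text{in }\R^2_+,
\end{equation}
where $f$ is nondecreasing and vanishes on $(-\infty,0]$. Its odd extension is a traveling wave. It is a \emph{Sadovskii vortex} if the support of this extension contains a disc centered on the axis.

For $1<p\le\infty$, Abe, Choi, Jeong, Sim and Woo \cite{ACJSW} maximized $E$ under the constraints $\omega\ge0$, $I(\omega)\le1$, $\|\omega\|_p\le1$. They showed that the maximizers are Sadovskii vortices, and that they form an orbitally stable set under odd perturbations that keep the sign of $\omega$. We write $\cS(p)$ for the set of maximizers centered at $x_1=0$. The case $p=2$ is the Chaplygin--Lamb dipole. The elements of $\cS(\infty)$ are patches, with a common speed $W_\infty$.

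To linearize around a dipole, let $m$ be the measure $f'(\Psi)\dd\x$, so that $\nabla\omega=m\nabla\Psi$. For a patch $\omega=\one_{\{\Psi>k\}}$ with regular boundary, $m$ is the measure $\dd\ell/|\nabla\Psi|$ on $\{\Psi=k\}$, where $\ell$ is arc length. We extend $m$ evenly and $\Psi$ oddly to $\R^2$.

\begin{definition}\label{def:ev}
A number $\lambda$ with $\re\lambda>0$ is an \emph{unstable eigenvalue} if there are a nonconstant $\phi$, even in $x_2$, with $\nabla\phi\in L^2(\R^2)$, and $g\in L^2(m)$, such that $\sigma=gm$ satisfies
\begin{equation}\label{eq:lin}
-\Delta\phi=\sigma,\qquad \lambda\sigma+\operatorname{div}\big(\sigma\nabla^\perp\Psi+\omega\nabla^\perp\phi\big)=0\qquad\text{in }\mathcal D'(\R^2).
\end{equation}
We denote the set of these numbers by $\Sigma(\omega)$.
\end{definition}

Thus $e^{\lambda t}\nabla^\perp\phi$ is a finite-energy solution of the linearized Euler equations in the moving frame, and it breaks the mirror symmetry. Its vorticity is an integrable function with compact support or, for a patch, a displacement of the boundary. Multiplicities are specified in Subsection~\ref{sec:red}.

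\subsection{Main Results}

\begin{theorem}[Instability of Sadovskii vortices]\label{thm:A}
For all sufficiently large $p<\infty$, every $\omega\in\cS(p)$ has unstable eigenvalues. More precisely, let $\Lambda=\sqrt p/(2\pi)$. The following hold as $p\to\infty$, uniformly in $\omega\in\cS(p)$.
\begin{itemize}
\item[(i)] \textbf{Growth rate.} $\max\{\re\lambda:\lambda\in\Sigma(\omega)\}=(1+o(1))\Lambda$.
\item[(ii)] \textbf{Weyl law.} For fixed $b\in(0,1)$, the eigenvalues with $\re\lambda>b\Lambda$ satisfy $\im\lambda=o(\Lambda)$, and their number is $\big(2(1-b)+o(1)\big)\sqrt p$.
\end{itemize}
\end{theorem}

The Chaplygin--Lamb dipole is spectrally stable without any symmetry assumption \cite{LSZ}; see also \cite{NV}. Stability is therefore lost along the family $\cS(p)$.

The instability requires neither contact nor low regularity. Fix $\chi\in C^\infty(\R)$ which equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and is strictly increasing in between. We measure the distance of a dipole from the Sadovskii patches by
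\[
d(\omega,W)=\inf_{\omega_*\in\cS(\infty)}\|\omega-\omega_*\|_1+|W-W_\infty|.
\]

\begin{theorem}[Patch pairs and smooth vortices]\label{thm:B}
For $k>0$, let either $f_k=\one_{(k,\infty)}$ or $f_k=\chi(\cdot/k)$.
\begin{itemize}
\item[(i)] \textbf{Existence.} For small $k$ there are dipoles $\omega_k=f_k(\Psi_k)$ with uniformly bounded supports and $d(\omega_k,W_k)\to0$ as $k\to0$. In the first case they are pairs of patches whose gap is comparable to $k$. In the second case they are Sadovskii vortices of class $C_c^\infty(\R^2)$.
\item[(ii)] \textbf{Instability.} Let $\Lambda=\pi^{-1}\sqrt{\log(1/k)}$. For any family as in \textup{(i)},
\[
\max\{\re\lambda:\lambda\in\Sigma(\omega_k)\}=(1+o(1))\Lambda\qquad\text{as }k\to0.
\]
For fixed $b\in(0,1)$, the eigenvalues with $\re\lambda>b\Lambda$ satisfy $\im\lambda=o(\Lambda)$, and their number is $4\big(\sqrt{1-b^2}-b\arccos b+o(1)\big)\Lambda$.
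\end{itemize}
\end{theorem}

The last result concerns steady flows. A \emph{translating pair} is a traveling wave $\one_{\Omega^+}-\one_{\Omega^-}$, where $\Omega^\pm$ are bounded simply connected $C^1$ domains with disjoint closures. We write $\Omega^*$ for the reflection of $\Omega$ in the $x_1$-axis.

\begin{theorem}[Symmetry breaking]\label{thm:C}
For every $\eps>0$ there are $k_0,W>0$ and a continuous curve of dipoles $\one_{\Omega_k}=\one_{\{\Psi_k>k\}}$, $0<k\le k_0$, with speed $W$ and $d(\one_{\Omega_k},W)<\eps$, which has the following property. There is a sequence $k_j\downarrow0$ such that each $\one_{\Omega_{k_j}}-\one_{\Omega_{k_j}^*}$ is a limit, with uniform convergence of the boundaries, of translating pairs $\one_{\Omega^+}-\one_{\Omega^-}$ with speed $W$ for which
\[
|\Omega^+|=|\Omega^-|,\qquad\text{but $\Omega^-$ is not the mirror image of $\Omega^+$ in any line.}
\]
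\end{theorem}

\subsection{Reduction to the Half-Plane}\label{sec:red}

From now on $m$ is restricted to $\R^2_+$, and $\langle\cdot,\cdot\rangle_m$, $\|\cdot\|_m$ refer to $L^2(m)$. The flow of $\nabla^\perp\Psi$ preserves $m$, so its generator $D=\nabla^\perp\Psi\cdot\nabla$ is skew-adjoint on $L^2(m)$. Let $\cH$ be the space of functions on $\R^2_+$ modulo constants, with norm $\|\nabla\phi\|_2$ and with no boundary condition. For the dipoles considered here, its elements belong to $L^2(m)$ by Lemma~\ref{lem:dec}.

The second equation of \eqref{eq:lin} reads $\lambda g+D(g-\phi)=0$, that is, $g=M_\lambda\phi$ with $M_\lambda=D(\lambda+D)^{-1}$. Define $K(\lambda)$ on $\cH$ by
\begin{equation}\label{eq:K}
(K(\lambda)\phi,\tilde\phi)_\cH=\langle M_\lambda\phi,\tilde\phi\rangle_m .
\end{equation}
The right side is unchanged when constants are added to $\phi$ or $\tilde\phi$. Then $\lambda\in\Sigma(\omega)$ if and only if $1-K(\lambda)$ has a kernel. We count $\lambda$ with its algebraic multiplicity as a characteristic value of this analytic operator function \cite{GS}. This form of the eigenvalue problem is due to Z.~Lin \cite{ZLin}.

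\subsection{Key Ideas}

\noindent\textbf{A long cylinder at each contact point.}
The Sadovskii patch meets the axis at two stagnation points, where the strain is logarithmically infinite. For a nearby dipole the strain is finite, of a large size $T$, with $T\approx p$ or $T\approx\log(1/k)$. Let $r$ be the distance to such a point. In the variable $s=\log(1/r)$, its neighborhood is a cylinder, and the streamlines carrying $m$ descend to a depth of order $T$ and return. An even stream function can be almost constant on the cross-sections of this cylinder, which an odd one cannot. Such functions have little kinetic energy, and they produce the instability.

\medskip
\noindent\textbf{A self-adjoint model.}
A particle descends and returns at almost the same speed $a(s)$, the local strain. For $|\lambda|\approx\sqrt T$, the skew parts of $M_\lambda$ on the two legs therefore cancel to leading order. What remains is a one-dimensional self-adjoint problem with the dispersion relation
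\[
\lambda^2=\frac2\pi\,\omega(s)\,a(s)-a(s)^2\xi^2 ,
\]
where $\omega(s)$ is the vorticity in the core at depth $s$. The error is small in norm, but not necessarily smaller than the spacing of the eigenvalues. We transfer the eigenvalue count by comparing two Fredholm determinants off the real axis.

\medskip
\noindent\textbf{Unbounded Morse index.}
The same radial functions show that the Morse index of a patch pair tends to infinity as the gap closes. Within the odd class the index stays equal to one. Hence the symmetric pairs form a curve, and all the bifurcations forced by the growth of the index break the symmetry. An unbounded index was used in a similar way for water waves near the highest wave \cite{Pl,BDT}.

\subsection{Related Topics}

\noindent\textbf{Stability of dipoles.}
Within the odd class, a Sadovskii patch is nondegenerate \cite{dPMW}, and the Chaplygin--Lamb dipole is stable even without a sign condition \cite{ACJQ}. Without symmetry, the linearized flow around the Chaplygin--Lamb dipole is analyzed in \cite{LSZ,NV}. The stability and bifurcations of patch pairs have been studied numerically in \cite{Dr,LFW}. We know of no earlier proof that an energy-maximizing dipole has unstable eigenvalues for the planar equations.

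\medskip
\noindent\textbf{Steady pairs.}
Symmetric patch pairs were constructed near point vortices in \cite{HM} and continued globally in \cite{GH}. The asymmetric pairs of \cite{HH} are small patches that are allowed different sizes and strengths. In Theorem~\ref{thm:C} the data are symmetric and the asymmetry is spontaneous.

\medskip
\noindent\textbf{Geometry and regularity.}
We rely on the description of $\cS(\infty)$ and of the limit $p\to\infty$ by Qin, Sim and Woo \cite{QSW}. The existence of $C^\infty$ touching dipoles, asked about in \cite{ACJSW}, is a simple by-product of our construction. A smooth compactly supported dipole close to the Chaplygin--Lamb dipole was constructed in \cite{CZ}.

\subsection{Open Problems}

Theorems~\ref{thm:A} and \ref{thm:B} concern the linearized equations; nonlinear instability is not proved here. The argument does not locate the value of $p$ at which stability is lost. The global behavior of the asymmetric branches is also unknown.

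\subsection{Organization of the Paper}

Section~\ref{sec:geo} describes flows close to the Sadovskii patch and proves Theorem~\ref{thm:B}(i). Section~\ref{sec:model} reduces $K(\lambda)$ to the model operator. Section~\ref{sec:count} proves the instability results, and Section~\ref{sec:bif} proves Theorem~\ref{thm:C}.

\section{Dipoles near the Sadovskii Patch}\label{sec:geo}

\subsection{Properties of Maximizers}

We use the following results from \cite{ACJSW} and \cite[Theorems 1.1, 1.3, 1.5, 1.8 and Lemma 2.3]{QSW}.
\begin{itemize}
\item[(a)] Each element of $\cS(\infty)$ is Steiner symmetric and equals $\one_\Omega$, where $\Omega=\{\Psi>0\}$ and $W=W_\infty>0$. The sets $\Omega$ lie between two fixed half-discs centered at the origin.
\item[(b)] Each such $\Omega$ is convex. Its free boundary is locally $C^2$ in $\R^2_+$ and meets the axis orthogonally, at the two zeros of $\partial_2\Psi(\cdot,0)$.
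\item[(c)] For $p<\infty$, each $\omega\in\cS(p)$ is a dipole with $f(c)=(c_+/\kappa_p)^{1/(p-1)}$ and speed $W_p$. As $p\to\infty$, $\kappa_p$ has a positive limit, the supports stay bounded, and $d(\omega,W_p)\to0$ uniformly. The stream functions are uniformly bounded, so $\omega\le2$ for large $p$.
\end{itemize}
Fix a point $\bo$ on the positive $x_2$-axis inside the smaller half-disc in (a). Fix a large half-disc $\B$ centered at the origin such that $\frac14\B$ contains the supports in (a) and (c). It may be enlarged to contain any given bounded family of supports. Let $E_\infty$ be the energy of the elements of $\cS(\infty)$.

\begin{lemma}\label{lem:cpt}
Let $\omega_n$ be Steiner symmetric, with $0\le\omega_n\le\one_\B$, $\limsup I(\omega_n)\le1$ and $\liminf E(\omega_n)\ge E_\infty$. Then a subsequence converges in $L^1$ to an element of $\cS(\infty)$. In particular, $\cS(\infty)$ is compact.
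\end{lemma}

\begin{proof}
The energy is weak-$*$ continuous on this class, so a weak-$*$ limit belongs to $\cS(\infty)$. The limit takes only the values $0$ and $1$, and hence the convergence is strong.
\end{proof}

\subsection{Streamlines near the Contact Points}

In this subsection $\omega\neq0$ is any Steiner symmetric function with $0\le\omega\le2\cdot\one_\B$, and $\Psi=\cG[\omega]-Wx_2$ with $d(\omega,W)$ small. By the Poisson formula, $\partial_2\Psi(\cdot,0)$ is strictly decreasing in $|x_1|$. It thus has exactly two zeros $\pm x_*$. Around $(\pm x_*,0)$ we use the coordinates
\[
X=x_*\mp x_1=r\cos\theta,\qquad Y=x_2=r\sin\theta,
\]
and we define the strain at scale $r$ by
\[
A(r)=\frac1\pi\int_r^\infty\int_0^\pi\omega(r',\theta)\sin2\theta\dd\theta\,\frac{\dd r'}{r'} .
\]
Steiner symmetry gives $\omega(r,\theta)\ge\omega(r,\pi-\theta)$ for $\theta<\pi/2$. Hence $0\le-rA'(r)\le C$.

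The following expansions are of the type introduced in \cite{KS,Zl}:
\begin{equation}\label{eq:exp}
(\partial_X\Psi,\partial_Y\Psi)=A(r)\,(Y,X)+O(r),\qquad \Psi=Y\big(A(r)X+O(r)\big).
\end{equation}
To prove them, put $Z=X+iY$ and extend $\omega$ oddly. Since $\nabla\Psi$ vanishes at $Z=0$,
\[
\partial_X\Psi-i\partial_Y\Psi=\frac1{2\pi}\int_{\R^2}\Big(\frac1{Z'-Z}-\frac1{Z'}\Big)\omega(Z')
=\frac Z{2\pi}\int_{|Z'|>r}\frac{\omega(Z')}{Z'^2}+O(r)=-iA(r)Z+O(r),
\]
as one sees by splitting at $|Z'|=2r$. The second formula follows by integrating in $Y$ and using $|X|\log(r/|X|)\le r$.

By (b), $A(r)\to\infty$ as $r\to0$ for each element of $\cS(\infty)$. Monotonicity and compactness give the following statement:
\begin{equation}\label{eq:large}
\text{for every $N$ there are $\rho,\delta>0$ such that $A(\rho)\ge N$ whenever $d(\omega,W)\le\delta$.}
\end{equation}
For a small $r_0$ chosen below, let $\B_\pm$ be the half-discs of radius $r_0$ around $(\pm x_*,0)$. Set $\varrho=r$ in $\B_\pm$ and $\varrho=r_0$ elsewhere, and define
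\[
s=\log(r_0/r),\qquad a(s)=A(r),\qquad \Gamma_c=\{\Psi=c\},\qquad L(c)=\log(r_0/\sqrt c).
\]
We call $s$ the \emph{depth}. Time along a streamline is denoted by $t$, so $\dd t=\dd\ell/|\nabla\Psi|$.

\begin{lemma}\label{lem:geo}
There are $r_0,c_0,\delta_0,C>0$, with $c_0<r_0^2$, such that the following hold if $d(\omega,W)\le\delta_0$.
\begin{itemize}
\item[(i)] $\{\Psi>0\}\subset\frac12\B$, $\Psi(\bo)>c_0$, and $\Psi\ge x_2/C$ near the origin.
\item[(ii)] On $\{0<\Psi\le c_0\}$,
\[
C^{-1}\varrho A(\varrho)\le(\bo-\x)\cdot\nabla\Psi,\qquad |\nabla\Psi|\le C\varrho A(\varrho).
\]
Thus, for $0<c\le c_0$, $\Gamma_c$ is a closed $C^1$ curve, star-shaped about $\bo$, and
\begin{equation}\label{eq:trace}
\int_{\Gamma_c}|v|\dd\ell\le C\int_{\{\Psi>c\}}\big(|\nabla v|+|v|\big)\dd\x\qquad\text{for }v\in W^{1,1}.
\end{equation}
\item[(iii)] For $0<c\le c_0$, the part of $\Gamma_c\cap\B_\pm$ with $s\le L(c)$ consists of two arcs, called the legs. A particle descends one of them from depth $0$ to depth $L(c)$ and ascends the other. On both,
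\[
\big|\,|\mathrm ds/\mathrm dt|-a(s)\big|\le C_0\le a(s)/2 ,
\]
where $C_0$ is an absolute constant.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:large} we can choose $r_0$ and $\delta_0$ so that $A\ge N$ in $\B_\pm$, with $N$ as large as we wish. There $\Psi>0$ implies $X\ge-Cr/A$, by \eqref{eq:exp}. Both components of $\bo-\x$ in the $(X,Y)$ frame are bounded below by a positive constant. So \eqref{eq:exp} gives the inequalities of (ii) in $\B_\pm$.

Now take $\one_\Omega\in\cS(\infty)$, with relative stream function $\Psi_*$. It is positive in $\Omega$. By the strong maximum principle and the monotonicity on the axis, $\Psi_*/x_2$ is negative in $\overline{\R^2_+}\setminus\overline\Omega$. By Hopf's lemma and convexity, $(\bo-\x)\cdot\nabla\Psi_*>0$ on $\partial\Omega$ away from the two corners. If $(\omega,W)$ is close to $(\one_\Omega,W_\infty)$, then $\nabla\Psi$ and $\Psi/x_2$ are uniformly close to $\nabla\Psi_*$ and $\Psi_*/x_2$. For small $c_0$, the set $\{0<\Psi\le c_0\}$ then lies in a small neighborhood of $\partial\Omega$. This proves (i), and the inequalities of (ii) outside $\B_\pm$, with uniform constants by compactness. Inequality \eqref{eq:trace} is the divergence theorem for $|v|(\x-\bo)$.

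If $\sqrt c\le r\le r_0$ and $\Psi=c$, then \eqref{eq:exp} shows that $\theta$ is within $O(1/A)$ of $0$ or of $\pi/2$. On these two intervals $\partial_\theta\Psi=\pm Ar^2+O(r^2)$, with opposite signs. Moreover $\Psi>c$ at $\theta=\pi/4$, and $\Psi=0$ at $\theta=0,\pi$. Each interval therefore contains exactly one solution. Since $|\mathrm ds/\mathrm dt|=|\partial_\theta\Psi|/r^2$, (iii) follows.
\end{proof}

\subsection{Existence of Patch Pairs and Smooth Vortices}\label{sec:exist}

\begin{proof}[Proof of Theorem~\ref{thm:B}(i)]
For $0\le w\le1$, let $J(w)=w$ in the patch case and $J(w)=\int_0^w\chi^{-1}$ in the smooth case. Maximize
\begin{equation}\label{eq:var}
E(\omega)-k\int J(\omega)\dd\x\qquad\text{subject to}\qquad 0\le\omega\le\one_\B,\quad I(\omega)\le1 .
\end{equation}
Since $J$ is convex, the functional is weak-$*$ upper semicontinuous, and a maximizer $\omega_k$ exists. By Riesz's rearrangement inequality in $x_1$, we may take it Steiner symmetric.

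Since $E$ is convex, $\omega_k$ also maximizes the concave functional $\int(\cG[\omega_k]\,\omega-kJ(\omega))$. Hence there is a multiplier $W_k\ge0$ such that $\omega_k(\x)$ maximizes $w\Psi_k(\x)-kJ(w)$ over $[0,1]$, for a.e.\ $\x\in\B$. This means $\omega_k=f_k(\Psi_k)$ in $\B$. In the patch case we use here that $\omega_k=-\Delta\Psi_k=0$ a.e.\ on $\{\Psi_k=k\}$.

By Lemma~\ref{lem:cpt}, every sequence $k\to0$ has a subsequence along which $\omega_k\to\one_\Omega\in\cS(\infty)$. The numbers $W_k\le\|\nabla\cG[\omega_k]\|_\infty$ are bounded. Any limit of them equals $\cG[\one_\Omega]/x_2$ on the free boundary of $\Omega$, and so equals $W_\infty$. Thus $d(\omega_k,W_k)\to0$. By Lemma~\ref{lem:geo}(i), equation \eqref{eq:dipole} holds in all of $\R^2_+$. The same lemma and the bound $\Psi_k\le Cx_2$ give the size of the gap in the first case and the contact in the second.

In the smooth case, elliptic regularity gives $\Psi_k\in C^\infty(\overline{\R^2_+})$. Since $\chi$ is flat at $0$ and $\Psi_k=0$ on the axis, all derivatives of $\omega_k$ vanish there. Its odd extension is therefore smooth.
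\end{proof}

\subsection{Asymptotics of the Strain}

From here to the end of Section~\ref{sec:count} we consider a sequence of dipoles from Theorem~\ref{thm:A} with $p\to\infty$, or from Theorem~\ref{thm:B} with $k\to0$. The index is omitted. In the two cases we set, respectively,
\[
T=p-1,\quad \Theta(\tau)=e^{-2\tau};\qquad\qquad T=\tfrac12\log(1/k),\quad \Theta(\tau)=\one_{\{\tau<1\}} .
\]
The explicit formulas for $f$ show that, for each fixed $C'$,
\begin{equation}\label{eq:f}
f(C'e^{-T\tau})\le Ce^{-\tau}\quad(\tau\ge0),\qquad
f(c)\to\Theta(\tau)\quad\text{if}\quad\frac{\log(1/c)}{2T}\to\tau\in(0,\infty)\setminus\{1\}.
\end{equation}
Define
\[
\alpha(\tau)=\frac1\pi\int_0^\tau\Theta,\qquad z_*^2=\frac2\pi\sup_\tau\alpha(\tau)\Theta(\tau).
\]

\begin{lemma}\label{lem:strain}
We have $a(T\tau)/T\to\alpha(\tau)$ uniformly on $[0,\infty)$. In particular $a\le CT$, and
\begin{equation}\label{eq:zstar}
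\frac2{\pi T}\sup_{s\ge0}a(s)f(r_0^2e^{-2s})\le z_*^2+o(1).
\end{equation}
\end{lemma}

\begin{proof}
We have $a'(s)=\frac1\pi\int_0^\pi\omega\sin2\theta\dd\theta$, so $a(s)\le C(1+s)$. By \eqref{eq:exp}, $\Psi\le Ce^{-s}$ at depth $s$. Then \eqref{eq:f} gives $0\le a'(T\tau)\le Ce^{-\tau}$.

Fix $\tau\notin\{0,1\}$ and $\theta$, and let $s=T\tau$. By \eqref{eq:large}, $a(s)\to\infty$. If $\theta>\pi/2$, then $\Psi<0$ eventually. If $0<\theta<\pi/2$, then $\Psi$ is comparable to $a(s)r^2$, so $\omega\to\Theta(\tau)$ by \eqref{eq:f}. By dominated convergence, $a'(T\,\cdot)\to\Theta/\pi$ in $L^1(0,\infty)$. This proves the first claim. Inequality \eqref{eq:zstar} follows from it, from \eqref{eq:f}, and from the monotonicity of $f$.
\end{proof}

We call the part of $\Gamma_c\cap\B_\pm$ with $s>L(c)$ a \emph{tip}. On it $c\le CTr^2$ by \eqref{eq:exp}, so $s\le L(c)+C\log T$. Applying \eqref{eq:trace} to cutoffs of dyadic annuli, we get
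\begin{equation}\label{eq:tip}
\int_{\rm tip}\frac{\dd\ell}r\le C\log T,\qquad \int_{\rm tip}\dd t\le\frac{C\log T}{a(L(c))}.
\end{equation}
Finally, the coarea formula gives
\begin{equation}\label{eq:coarea}
\int_{\{\Psi\le c_0\}}v\dd m=\int_0^{c_0}\oint_{\Gamma_c}v\dd t\dd f(c),\qquad\text{while}\quad m\le CT^{-1}\dd\x\quad\text{on }\{\Psi>c_0\}.
\end{equation}
The measure $\mathrm df$ has mass at most $2$ on $(0,c_0]$.

\section{Reduction to a One-Dimensional Operator}\label{sec:model}

\subsection{Radial Part of a Stream Function}

For $h=(h_+,h_-)\in L^2(0,\infty)^2$, let
\[
Rh=\frac1{\sqrt\pi}\int_0^sh_\pm\quad\text{in }\B_\pm,\qquad Rh=0\quad\text{elsewhere}.
\]
Then $R$ is an isometry into $\cH$. Its adjoint is $R^*\phi=\sqrt\pi(\phi_+',\phi_-')$, where $\phi_\pm(s)$ is the mean of $\phi$ on the half-circle of depth $s$ in $\B_\pm$. We also use the average $Sh(s)=\int_{s-1}^sh$, with $h$ extended by zero. It is a contraction on $L^2$, it maps $L^2$ boundedly into $H^1$, and $Sh(0)=0$.

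\begin{lemma}\label{lem:dec}
Let $0<\eps<1$ and let $T$ be large, depending on $\eps$. Every $\phi$ with $\|\nabla\phi\|_2=1$ belongs to $L^2(m)$ and can be written in $\B$ as
\[
\phi=u+v+e,\qquad u=RSR^*\phi,
\]
where
\[
\|Du\|_m\le C\sqrt T,\qquad \|Dv\|_m\le C_\eps,\qquad\|e\|_m\le\eps .
\]
Moreover $\oint_{\Gamma_c}|Du|^2\dd t\le CT$ for all $c\le c_0$. For any two such decompositions,
\[
|\langle D(u+v),\tilde u+\tilde v\rangle_m|\le C_\eps .
\]
\end{lemma}

\begin{proof}
We may assume that $\phi$ has mean zero on $\B$, since constants can be put into $v$. Let
\[
\|\zeta\|_*^2=\int_{2\B}\big(|\nabla\zeta|^2+|\zeta|^2/\varrho^2\big)\dd\x .
\]
Suppose that $\zeta$ is supported in $\{\varrho\le\rho\}$; for $\rho=r_0$ this is no restriction. Lemma~\ref{lem:geo}(ii), with \eqref{eq:trace} applied to $|\zeta|^2/\varrho$, gives
\begin{equation}\label{eq:tr2}
\oint_{\Gamma_c}|\zeta|^2\dd t\le\frac C{A(\rho)}\big(\|\nabla\zeta\|_{L^2(\B)}+\|\zeta/\varrho\|_{L^2(\B)}\big)\|\zeta/\varrho\|_{L^2(\B)} .
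\end{equation}

Let $h=R^*\phi$. Choose $v_0$ with $\|v_0\|_{W^{1,\infty}}\le C$ and $v_0=\phi_\pm(0)$ in $\B_\pm$, and set $\zeta=\phi-u-v_0$. In $\B_\pm$,
\[
\zeta=\big(\phi-\phi_\pm(s)\big)+\frac1{\sqrt\pi}\int_{s-1}^s(1-s+s')\,h_\pm(s')\dd s' .
\]
Poincar\'e's inequality, on half-circles and on $2\B$, and Young's inequality give $\|\zeta\|_*\le C$.

Split $\zeta=\zeta_1+\zeta_2$ by a cutoff, with $\zeta_1$ supported in $\{\varrho\le\rho\}$, $\zeta_2$ supported in $\{\varrho\ge\rho/2\}$, and $\|\zeta_i\|_*\le C$. Let $\zeta_3$ be the mollification of the even extension of $\zeta_2$ at a scale $\delta\ll\rho$. Then $\zeta_3$ is Lipschitz on $\B$ with constant $C_\delta$, and $\|(\zeta_2-\zeta_3)/\varrho\|_{L^2(\B)}\le C\delta/\rho$. Set
\[
v=v_0+\zeta_3,\qquad e=\zeta_1+(\zeta_2-\zeta_3).
\]
By \eqref{eq:tr2} and \eqref{eq:coarea}, $\|e\|_m^2\le C\big(A(\rho)^{-1}+\delta/\rho+T^{-1}\big)$. By \eqref{eq:large} we can choose $\rho$, and then $\delta$, so that this is at most $\eps^2$ for large $T$.

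The curves $\Gamma_c$ have bounded length, so $\|Dv\|_m\le C_\eps$. Since $|\nabla\Psi|\le CTr$ in $\B_\pm$, inequality \eqref{eq:trace} gives
\[
\oint_{\Gamma_c}|Du|^2\dd t\le CT\sum_\pm\int_{\Gamma_c\cap\B_\pm}\frac{|Sh_\pm|^2}r\dd\ell\le CT\|Sh\|_{H^1}^2\le CT .
\]
Next, $|u|\le\sqrt s$ gives $\oint_{\Gamma_c}(1+|u|^2)\dd t\le C(L(c)+\log T)^2$. This is integrable with respect to $\mathrm df$, so $\phi\in L^2(m)$.

Finally, for Lipschitz functions $w,\tilde w$ on $\{\Psi\ge c\}$, Stokes' theorem gives
\[
\Big|\oint_{\Gamma_c}Dw\;\overline{\tilde w}\dd t\Big|\le\|\nabla w\|_{L^2(\B)}\|\nabla\tilde w\|_{L^2(\B)}.
\]
This proves the last assertion. In each estimate, the region $\{\Psi>c_0\}$ is covered by \eqref{eq:coarea}.
\end{proof}

\subsection{The Model Operator}

Write $\lambda=\sqrt Tz$, and let $\vartheta(s)=\int_0^s\mathrm ds'/a(s')$ be the approximate travel time along a leg. For $s,s'\le L=L(c)$ define
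\begin{equation}\label{eq:Gc}
G_c(s,s')=\frac1{\pi\lambda}\Big(e^{-\lambda|\vartheta(s)-\vartheta(s')|}-e^{-\lambda(2\vartheta(L)-\vartheta(s)-\vartheta(s'))}\Big),
\end{equation}
and set $G_c=0$ otherwise. Let $G(z)$ be the operator on $L^2(0,\infty)$ with kernel $\int_0^{c_0}G_c\dd f(c)$, and put
\[
K_0(z)=RS^*\big(G(z)\oplus G(z)\big)SR^* .
\]
In the variable $\vartheta$, the kernel $\frac\pi2G_c$ is the Green function of $\lambda^2-\partial_\vartheta^2$ on $(-\infty,\vartheta(L))$ with a Dirichlet condition. Also $h\dd s=ah\dd\vartheta$ and $\int|ah|^2\dd\vartheta=\int a|h|^2\dd s$. Taking the direct integral over $c$, we obtain
\begin{equation}\label{eq:BPB}
K_0(z)=B^*(z^2+P)^{-1}B,\qquad P=P^*\ge0,\qquad \|B\|^2\le z_*^2+o(1),
\end{equation}
with $B$ and $P$ independent of $z$. The norm bound is \eqref{eq:zstar}, because $L(c)>s$ means $c<r_0^2e^{-2s}$.

\begin{proposition}\label{prop:model}
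$\|K(\sqrt Tz)-K_0(z)\|\to0$, uniformly on compact subsets of $\{\re z>0\}$.
\end{proposition}

\begin{proof}
Let $\phi,\tilde\phi$ be unit vectors of $\cH$, decomposed as in Lemma~\ref{lem:dec}.

\emph{Step 1: only the radial parts matter.} Since $D$ is skew-adjoint,
\[
\|(\lambda+D)^{-1}\|\le CT^{-1/2},\qquad\|M_\lambda\|\le C,\qquad \|M_\lambda w\|_m+\|M_\lambda^*w\|_m\le CT^{-1/2}\|Dw\|_m .
\]
Hence the terms of $\langle M_\lambda\phi,\tilde\phi\rangle_m$ that contain $e$ or $\tilde e$ are $O(\eps)+o(1)$. For $w=u+v$ and $\tilde w=\tilde u+\tilde v$ we have the identity
\[
\langle M_\lambda w,\tilde w\rangle_m=\lambda^{-1}\langle Dw,\tilde w\rangle_m+\lambda^{-1}\langle(\lambda+D)^{-1}Dw,D\tilde w\rangle_m .
\]
By Lemma~\ref{lem:dec} and \eqref{eq:coarea}, it follows that
\begin{equation}\label{eq:step1}
\langle M_\lambda\phi,\tilde\phi\rangle_m=\int_0^{c_0}F_c\dd f(c)+O(\eps)+o(1),\qquad F_c=\frac1\lambda\oint_{\Gamma_c}\big((\lambda+D)^{-1}Du\big)\,\overline{D\tilde u}\dd t .
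\end{equation}
On $\Gamma_c$, the operator $(\lambda+D)^{-1}$ is convolution with $e^{-\lambda t}\one_{\{t>0\}}$, acting on periodic functions. We evaluate $F_c$ up to an error $o(1)$ that is uniform in $c$. Put $h=SR^*\phi$ and $\tilde h=SR^*\tilde\phi$. In $\B_\pm$ we have $Du\dd t=\pi^{-1/2}h_\pm\dd s$, where $\mathrm ds$ carries the orientation of the motion. Elsewhere $Du=0$.

\emph{Step 2: negligible parts.} By \eqref{eq:tip}, the $L^1(\mathrm dt)$ norm of $Du$ on the tips is $O(\log T)$. The period of $\Gamma_c$ is bounded below, so the resolvent and its adjoint map $L^1$ to $L^2$ with norm $O(T^{-1/4})$. Removing the tips from $Du$ and $D\tilde u$ therefore changes $F_c$ by $O(T^{-1/4}\log T)$.

On the parts of the legs where $a<T^{3/4}$, the $L^2(\mathrm dt)$ norm of $Du$ is $O(T^{3/8})$. Removing these parts changes $F_c$ by $O(T^{-1/8})$. The same holds for the form of $G_c$, by the factorization that led to \eqref{eq:BPB}.

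The travel time between $\B_+$ and $\B_-$ is bounded below. Interactions between different passages through these half-discs are thus exponentially small in $\sqrt T$.

\emph{Step 3: one passage.} It remains to consider a source at depth $s'$ and a later point of the same passage at depth $s$, both on legs and both with $a\ge T^{3/4}$. Let $\Delta$ be the time between them. This pair contributes
\[
\pm(\pi\lambda)^{-1}e^{-\lambda\Delta}\,h(s')\overline{\tilde h(s)}\dd s'\dd s .
\]
If both points are on the descending leg, then $s>s'$. If both are on the ascending leg, then $s<s'$. In these two cases the sign is $+$, and we put $\Delta_0=|\vartheta(s)-\vartheta(s')|$. If they are on different legs, the sign is $-$, and we put $\Delta_0=2\vartheta(L)-\vartheta(s)-\vartheta(s')$. Replacing $\Delta$ by $\Delta_0$ gives exactly the kernel \eqref{eq:Gc}.

By Lemma~\ref{lem:geo}(iii) and \eqref{eq:tip}, $|\Delta-\Delta_0|\le CT^{-3/4}(\Delta_0+\log T)$. Also $\Delta_0\ge|s-s'|/(CT)$. Hence
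\[
|\lambda|^{-1}\big|e^{-\lambda\Delta}-e^{-\lambda\Delta_0}\big|\le C\,T^{-3/4}\log T\;e^{-|s-s'|/(C\sqrt T)} .
\]
By Young's inequality this kernel has norm $O(T^{-1/4}\log T)$ on $L^2(\mathrm ds)$. We conclude that $F_c=\sum_\pm(G_ch_\pm,\tilde h_\pm)_{L^2}+o(1)$. Inserting this into \eqref{eq:step1} and letting $\eps\to0$ completes the proof.
\end{proof}

\section{Instability of Sadovskii Vortices}\label{sec:count}

\subsection{Eigenvalues of the Model}

For $z>0$ define
\[
\mathcal N(z)=\frac2\pi\int_0^\infty\frac1{\alpha(\tau)}\Big(\frac2\pi\alpha(\tau)\Theta(\tau)-z^2\Big)_+^{1/2}\dd\tau .
\]
This function is continuous, and it is positive exactly for $z<z_*$.

\begin{lemma}\label{lem:model}
The model operator has the following properties.
\begin{itemize}
\item[(i)] Its trace norm is $O(\sqrt T)$ on compact subsets of $\{\re z>0\}$.
\item[(ii)] For large $T$, $(1-K_0(z))^{-1}$ is uniformly bounded on compact subsets of $\{\re z>0\}\setminus(0,z_*]$.
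\item[(iii)] The zeros of $\mathcal D_0(z)=\det(1-K_0(z))$ in $\{\re z>0\}$ are real. For fixed $z>0$, the number of zeros in $(z,\infty)$ is $(\mathcal N(z)+o(1))\sqrt T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z>0$, and let $\mathsf g(s,s')$ be the kernel of the nonnegative operator $S^*G(z)S$. It is continuous. By \eqref{eq:f} and $a\le CT$,
\begin{equation}\label{eq:dom}
0\le\sqrt T\,\mathsf g(s,s')\le Ce^{-s/T}e^{-|s-s'|/(C\sqrt T)} .
\end{equation}
Thus $\operatorname{tr}K_0(1)\le C\sqrt T$. Since $(1+P)(z^2+P)^{-1}$ is bounded, \eqref{eq:BPB} gives (i).

Near a real point $z>z_*$ we have $\|K_0\|<1$ by \eqref{eq:BPB}. For nonreal $z$ and a unit vector $\phi$, the number $\nu=(K_0(z)\phi,\phi)$ satisfies
\[
|\nu|^2\le\|B\|^2\,\|(z^2+P)^{-1}B\phi\|^2=\|B\|^2\,\frac{|\im\nu|}{|\im z^2|}.
\]
So the numerical range of $K_0(z)$ stays at a positive distance from $1$. This proves (ii), and it shows that the zeros of $\mathcal D_0$ are real.

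For real $z$, every positive eigenvalue of $K_0(z)$ has a strictly negative derivative in $z$, by \eqref{eq:BPB}. Hence the number of zeros in $(z,\infty)$ equals the number of eigenvalues of $K_0(z)$ greater than $1$. We count these by the moment method of \cite{KMS}.

Fix $\tau\notin\{0,1\}$, and let $s=T\tau+\sqrt Ty$ and $s'=T\tau+\sqrt Ty'$. For small fixed $\delta\ge0$, the $\mathrm df$-measure of $\{L(c)>\max(s,s')+\delta T\}$ tends to $\Theta(\tau+\delta)$. If $\delta>0$, the second exponential in \eqref{eq:Gc} tends to zero on this set. By Lemma~\ref{lem:strain},
\[
\sqrt T\,\mathsf g(s,s')\to\frac{\Theta(\tau)}{\pi z}\,e^{-z|y-y'|/\alpha(\tau)} .
\]
The Fourier transform of the limit in $y-y'$ is
\[
\mathsf k(\tau,\xi)=\frac2\pi\,\frac{\alpha(\tau)\Theta(\tau)}{z^2+\alpha(\tau)^2\xi^2}.
\]
Write the trace of $(S^*GS)^j$ as a cyclic integral of kernels. Dominated convergence, justified by \eqref{eq:dom}, gives for every $j\ge1$
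\[
T^{-1/2}\operatorname{tr}K_0(z)^j\to\frac2{2\pi}\int_0^\infty\int_\R\mathsf k(\tau,\xi)^j\dd\xi\dd\tau .
\]
The factor $2$ accounts for the two contact points. The operators are uniformly bounded, and $\{\mathsf k=1\}$ is a null set. By polynomial approximation, $T^{-1/2}$ times the number of eigenvalues greater than $1$ tends to $\pi^{-1}|\{\mathsf k>1\}|=\mathcal N(z)$.
\end{proof}

\subsection{Eigenvalues of the Linearized Euler Equations}

\begin{lemma}\label{lem:apriori}
For large $T$, every $\lambda\in\Sigma(\omega)$ satisfies $|\lambda|\le C\sqrt T$.
\end{lemma}

\begin{proof}
Normalize $\langle g,\phi\rangle_m=\|\nabla\phi\|_2^2=1$. Pair the equation $\lambda g=-D(g-\phi)$ with $g-\phi$ and take real parts. Since $\re\lambda>0$, this gives $\|g\|_m=1$. Apply Lemma~\ref{lem:dec} with $\eps=\frac12$ and put $w=u+v$. Then $|\langle g,w\rangle_m|\ge\frac12$, while
\[
|\lambda\langle g,w\rangle_m|=|\langle g-e,Dw\rangle_m-\langle w,Dw\rangle_m|\le C\sqrt T.\qedhere
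\]
\end{proof}

\begin{theorem}\label{thm:count}
Fix $z_0>0$. The distance from $\lambda/\sqrt T$ to $[0,z_*]$ tends to zero, uniformly over $\lambda\in\Sigma(\omega)$ with $\re\lambda>z_0\sqrt T$. The number of these eigenvalues is $(\mathcal N(z_0)+o(1))\sqrt T$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:apriori}, the points $z=\lambda/\sqrt T$ in question lie in a fixed compact subset of an open rectangle $U\Subset\{\re z>0\}$. The first assertion then follows from Proposition~\ref{prop:model} and Lemma~\ref{lem:model}(ii).

Let $\mathcal E(z)=K(\sqrt Tz)-K_0(z)$, which tends to zero in norm on $U$. We have
\[
1-K=(1-\mathcal E)\big(1-(1-\mathcal E)^{-1}K_0\big).
\]
So the eigenvalues, with their multiplicities, are the zeros of the analytic function
\[
\mathcal D(z)=\det\big(1-(1-\mathcal E)^{-1}K_0\big).
\]
By Lemma~\ref{lem:model}(i), the subharmonic functions $T^{-1/2}\log|\mathcal D|$ and $T^{-1/2}\log|\mathcal D_0|$ are uniformly bounded above on $U$.

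On compact subsets of $U\setminus\R$ the second function is also bounded below, because $1/\mathcal D_0=\det(1+K_0(1-K_0)^{-1})$. On the same sets,
\[
\mathcal D/\mathcal D_0=\det\big(1-(1-K_0)^{-1}(1-\mathcal E)^{-1}\mathcal EK_0\big).
\]
The operator subtracted from $1$ has norm $o(1)$ and trace norm $o(\sqrt T)$. Hence $T^{-1/2}\log|\mathcal D/\mathcal D_0|\to0$ there.

A sequence of subharmonic functions that is bounded above, and has no subsequence tending to $-\infty$, is relatively compact in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}. The last convergence therefore holds in $L^1_{\rm loc}(U)$. Applying the Laplacian, we see that the zero-counting measures of $\mathcal D$ and $\mathcal D_0$, divided by $\sqrt T$, have the same weak limit. By Lemma~\ref{lem:model}(iii), this limit is the measure $-\mathrm d\mathcal N$ on the real axis. It has no atoms, and the count follows.
\end{proof}

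\begin{proof}[Proof of Theorems~\ref{thm:A} and \ref{thm:B}(ii)]
The sequence of dipoles was arbitrary, and $\mathcal N>0$ on $(0,z_*)$. So Theorem~\ref{thm:count} shows that the maximal growth rate is $(z_*+o(1))\sqrt T$. It remains to compute the constants.

For $\cS(p)$, put $y=1-e^{-2\tau}$. Then $\alpha=y/(2\pi)$, $\Theta=1-y$ and $z_*=1/(2\pi)$, and
\[
\mathcal N(bz_*)=\frac2\pi\int_0^1\frac{\big(y(1-y)-b^2/4\big)_+^{1/2}}{y(1-y)}\dd y=2(1-b).
\]
In the setting of Theorem~\ref{thm:B}, $\alpha=\tau/\pi$ for $\tau\le1$. Hence $z_*=\sqrt2/\pi$ and $z_*\sqrt T=\Lambda$, and
\[
\mathcal N(bz_*)=\frac{2\sqrt2}\pi\int_{b^2}^1\frac{\sqrt{\tau-b^2}}\tau\dd\tau=4z_*\big(\sqrt{1-b^2}-b\arccos b\big).\qedhere
\]
\end{proof}

\section{Asymmetric Translating Pairs}\label{sec:bif}

\subsection{The Action and Its Second Variation}

In this section $(\rho,\varphi)$ are polar coordinates about $\bo$. For a positive $q\in C(S^1)$ let $\Omega(q)=\{\rho^2<2q(\varphi)\}$, with boundary points $\x_q(\varphi)$. We assume $\overline{\Omega(q)}\subset\R^2_+$. Note that $|\Omega(q)|=\int q\dd\varphi$. The action
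\[
\cJ_k(q)=WI(\one_{\Omega(q)})+k|\Omega(q)|-E(\one_{\Omega(q)})
\]
has the $L^2$-gradient $k-\Psi_q(\x_q)$, where $\Psi_q=\cG[\one_{\Omega(q)}]-Wx_2$. The derivative of this gradient is $\beta-\mathsf G$. Here $\beta$ is multiplication by $-\rho^{-1}\partial_\rho\Psi_q(\x_q)$, and the kernel of $\mathsf G$ is the Dirichlet Green function at $(\x_q(\varphi),\x_q(\varphi'))$.

That kernel is bounded by $C(1+|\log|e^{i\varphi}-e^{i\varphi'}||)$, locally uniformly in $q$, and $\nabla\Psi_q$ depends continuously on $q$ in the uniform norm. Hence $\mathsf G$ is compact, and $\beta-\mathsf G$ depends continuously on $q$, on both $C(S^1)$ and $L^2(S^1)$. So the gradient is a $C^1$ map on $C(S^1)$.

A \emph{regular pair} will mean a dipole $\one_{\{\Psi>k\}}$ supported in $\B$, with $0<k\le c_0$ and $d\le\delta_0$. By Lemma~\ref{lem:geo}, it corresponds to a critical point $q$ of $\cJ_k$ with $\beta>0$, and $m=\mathrm d\varphi/\beta$. The number of negative directions of $\beta-\mathsf G$ and the dimension of its kernel are those of the form
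\[
Q(\phi)=\int_{\R^2_+}|\nabla\phi|^2\dd\x-\int\phi^2\dd m,\qquad\phi=0\text{ on the axis}.
\]
We call the first number the \emph{odd index}. Writing $\psi=\cG[\omega]$, we have $\partial_1\psi\in\ker Q$.

The next lemma combines nodal lines with Pohozaev identities, in the manner of C.-S.~Lin \cite{CSLin}.

\begin{lemma}\label{lem:nondeg}
If a regular pair has odd index at most one, then $\ker Q$ is spanned by $\partial_1\psi$.
\end{lemma}

\begin{proof}
An element $\phi=\cG[\phi m]$ of $\ker Q$ is continuous and harmonic off $\Gamma_k$. If it vanishes on an open set, then it vanishes on $\Gamma_k$, and so everywhere. Courant's argument therefore applies, and a nonzero element has at most two nodal domains. An element that is odd in $x_1$ thus has one sign in $\{x_1>0\}$. Two such elements cannot be orthogonal in $L^2(m)$, so they are all multiples of $\partial_1\psi$.

Suppose that $0\ne\phi\in\ker Q$ is even in $x_1$. Put
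\[
V=\partial_2\psi(\cdot,0),\qquad v=\partial_2\phi(\cdot,0),\qquad \gamma=\int\phi\dd m,\qquad\mu=\int x_2\phi\dd m .
\]
Then $v\not\equiv0$, $\int_\R v=\gamma$, and $\pi x_1^2v\to\mu$ as $x_1\to\infty$. By Hopf's lemma, $V'<0$ on $(0,\infty)$. We have
\[
-\Delta(\x\cdot\nabla\psi-2\psi)=(\x\cdot\nabla\psi-Wx_2)\,m,\qquad -\Delta\partial_2\psi=(\partial_2\psi-W)\,m,
\]
and $\psi=k+Wx_2$ on $\Gamma_k$. Green's formula with $\phi$ gives
\begin{equation}\label{eq:poh}
W\mu+2k\gamma=0,\qquad W\gamma=\int_\R Vv\dd x_1 .
\end{equation}
Also $W\int\omega=\int\omega\,\partial_2\psi=\frac12\int_\R V^2$ and $\int_\R V=\int\omega$. Hence $V(0)>2W$, as observed for Sadovskii vortices in \cite{ACJSW}.

The first identity in \eqref{eq:poh} shows that $v$ changes sign. We claim that $w=v/|V'|$ has no critical point in $(0,\infty)$. Suppose $w'(x_0)=0$. Then $\eta=\phi+w(x_0)\partial_1\psi$ vanishes at $(x_0,0)$ to order at least three. So $\eta$ has at least three sectors of alternating sign there in $\R^2_+$. The first and third belong to the same nodal domain. A loop through $(x_0,0)$ in that domain encloses the second sector, and with it the whole of the other nodal domain. Consequently $\partial_2\eta(\cdot,0)$ does not change sign. Neither does its even part $v$, which is a contradiction.

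We may thus assume that $w$ is strictly increasing. Then $v>0$ for large $x_1$. Hence $\mu\ge0$, and $\gamma\le0$ by \eqref{eq:poh}. Choose $\bar x>0$ with $V(\bar x)=V(0)/2$. Since $\int_0^\infty(V-V(0)/2)V'=0$,
\[
\Big(W-\frac{V(0)}2\Big)\gamma=2\int_0^\infty\Big(V-\frac{V(0)}2\Big)\big(w-w(\bar x)\big)|V'|\dd x_1<0 .
\]
This gives $\gamma>0$, a contradiction.
\end{proof}

\subsection{The Symmetric Curve}

Let $\mathcal X\subset C(S^1)$ consist of the functions invariant under $\varphi\mapsto\pi-\varphi$.

\begin{proposition}\label{prop:curve}
For $0<\eps<\delta_0$ there are $k_0,W>0$ and a $C^1$ curve $q_k\in\mathcal X$, $0<k\le k_0$, of regular pairs with speed $W$ and $d<\eps$, along which $\beta-\mathsf G$ is invertible on $\mathcal X$.
\end{proposition}

\begin{proof}
Take a small $k_0$, and start from the patch that maximizes \eqref{eq:var} with $k=k_0$. Let $W$ be its speed. The only active constraint on $q$ is the impulse, so its odd index is at most one.

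At any regular pair with odd index at most one, Lemma~\ref{lem:nondeg} shows that $\beta-\mathsf G$ is invertible on $\mathcal X$. The implicit function theorem gives a unique local curve of critical points with the same $W$. Along it $\Omega(q)=\{\Psi_q>k\}$, by $C^1$-closeness of the stream functions. The simple zero eigenvalue persists, because $\partial_1\psi$ is always in the kernel. So the odd index stays at most one. Then $\partial_1\psi$ has only two nodal domains, and the patches remain Steiner symmetric.

Dilation of $\Omega$ about the origin gives $3WI+2k|\Omega|=4E$ at a critical point. Hence
\[
\cJ_k(q_k)=\tfrac14WI+\tfrac12k|\Omega|,\qquad\frac{\mathrm d}{\mathrm dk}\cJ_k(q_k)=|\Omega| .
\]
As $k$ decreases from $k_0$, the quantities $I$ and $E$ therefore change by only $O(k_0)$. If $k_0$ is small, Lemma~\ref{lem:cpt} gives $d\le\eps/2$ as long as the curve exists in $\B$. Lemma~\ref{lem:geo}(i) then keeps the patches in $\frac12\B$.

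Suppose the curve exists on $(k_1,k_0]$ with $k_1>0$. By Lemma~\ref{lem:geo}(ii), $q_k$ converges along a sequence $k\downarrow k_1$ to a regular pair. Its odd index is at most one, so the curve extends past $k_1$.
\end{proof}

\subsection{Bifurcation}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $q_k$ be the curve of Proposition~\ref{prop:curve}, and let
\[
\mathcal Y=\Big\{\eta\in\mathcal X:\int\eta\dd\varphi=\int\eta\sin\varphi\dd\varphi=0\Big\}.
\]
For $(q,\eta)\in\mathcal X\times\mathcal Y$ near $(q_k,0)$, set $\Omega^+=\Omega(q+\eta)$, $\Omega^-=\Omega(q-\eta)^*$ and $\omega=\one_{\Omega^+}-\one_{\Omega^-}$. The two areas are equal. Define
\[
\widetilde\cJ_k(q,\eta)=W\int_{\R^2}x_2\omega+k\int_{\R^2}|\omega|+\frac1{4\pi}\iint\log|\x-\x'|\,\omega(\x)\omega(\x')\dd\x\dd\x' .
\]
As before, its gradient is of class $C^1$. The functional is even in $\eta$, and $\widetilde\cJ_k(q,0)=2\cJ_k(q)$. Its Hessian at $(q_k,0)$ is the direct sum of the forms of $2(\beta-\mathsf G)$ on $\mathcal X$ and $2(\beta-\mathsf N)$ on $\mathcal Y$. Here $\mathsf N$ is defined like $\mathsf G$, with the Neumann Green function.

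\emph{Step 1: nontrivial critical points are asymmetric pairs.} Let $(q,\eta)\ne(q_k,0)$ be a critical point close to $(q_k,0)$. Then $\eta\ne0$, by the local uniqueness of $q_k$. Let $\Psi$ be the relative stream function of $\omega$. The two constraints in $\mathcal Y$ give multipliers $\nu_0,\nu_1$ such that
\[
\Psi(\x_{q+\eta})=k+\nu_0+\nu_1\sin\varphi,\qquad\Psi(\x^*_{q-\eta})=-k+\nu_0+\nu_1\sin\varphi .
\]
Both boundaries are $C^1$, by the implicit function theorem. Since $\int\omega=0$ and the Biot--Savart kernel is odd, $\int\omega\,\partial_2\Psi=0$. By the divergence theorem and $\partial_2\sin\varphi=\cos^2\varphi/\rho$, this reads
\[
\nu_1\Big(\int_{\Omega(q+\eta)}+\int_{\Omega(q-\eta)}\Big)\frac{\cos^2\varphi}\rho\dd\x=0 .
\]
So $\nu_1=0$, the function $\Psi$ is constant on each boundary, and $\omega$ is a translating pair with speed $W$.

Suppose that $\Omega^-$ were the mirror image of $\Omega^+$ in a line. Both centroids lie on the $x_2$-axis, so the line is horizontal. Then $\Omega(q-\eta)$ is a vertical translate of $\Omega(q+\eta)$. The integral $\int_\Omega\sin\varphi\dd\x$ is strictly increasing under upward translation of $\Omega$. It has the same value for these two sets, because $\eta\in\mathcal Y$. Hence $\eta=0$, a contradiction.

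\emph{Step 2: the index is unbounded.} Let $i(k)$ and $n(k)$ be the index and the nullity of $\beta-\mathsf N$ on $\mathcal Y$. Both are finite. For $2^{j+1}\le L(k)$, let $\phi_j=\sin(2^{-j}\pi s)$ on the parts of $\B_\pm$ where $2^j\le s\le2^{j+1}$, and let $\phi_j=0$ elsewhere. Lemma~\ref{lem:geo}(iii) and the bound $a(s)\le C(1+s)$ give
\[
\int|\nabla\phi_j|^2\dd\x\le C2^{-j},\qquad\int\phi_j^2\dd m\ge C^{-1}.
\]
The supports are essentially disjoint. So there is a fixed $j_0$ such that $\int|\nabla\phi|^2<\int\phi^2\dd m$ for every nonzero $\phi$ in the span of the $\phi_j$ with $j\ge j_0$.

On a subspace of codimension at most two, $\eta=\phi(\x_{q_k})/\beta$ belongs to $\mathcal Y$. The variational characterization of the Neumann energy then gives
\[
\int\eta\,\mathsf N\eta\dd\varphi\ge2\int\phi^2\dd m-\int|\nabla\phi|^2\dd\x>\int\phi^2\dd m=\int\beta\eta^2\dd\varphi .
\]
Thus $i(k)\to\infty$ as $k\to0$.

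\emph{Step 3: a change of index forces bifurcation.} Given $k'\le k_0$, choose $k''<k'$ with $i(k'')>i(k')+n(k')$. Suppose that nontrivial critical points accumulate at no $(q_k,0)$ with $k\in[k'',k']$. By compactness, these points are then isolated in balls of a fixed radius.

Choose a finite-dimensional $\mathcal V\subset\mathcal Y$ such that $\beta-\mathsf N$ is positive definite on its $L^2$-orthogonal complement in $\mathcal Y$, for all $k\in[k'',k']$. On this complement and on $\mathcal X$, the Hessian is Fredholm of index zero and injective, hence invertible. Solving for these variables by the implicit function theorem, we obtain even $C^2$ functions $j_k$ on a ball in $\mathcal V$, continuous in $k$ in the $C^1$ topology. The origin is a uniformly isolated critical point of $j_k$, with index $i(k)$ and nullity $n(k)$.

We use three standard properties of critical groups \cite[Chapter 8]{MW}. The groups $C_l(j_k,0)$ do not depend on $k$. They vanish unless $i(k)\le l\le i(k)+n(k)$. Their Euler characteristic is the local degree of $\nabla j_k$. By the choice of $k''$, all the groups vanish, so this degree is zero. But $\nabla j_k$ is an odd map, so its degree is odd by Borsuk's theorem.

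This contradiction shows that $[k'',k']$ contains a bifurcation point. Since $k'$ can be taken arbitrarily small, Step 1 completes the proof.
\end{proof}

\end{document}
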